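\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Dahlberg's theorem for nonsymmetric stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact decay of solutions at almost every point of a Lipschitz boundary for generators of strictly $2s$-stable processes with a smooth positive spectral density. No symmetry is assumed. The rate is obtained by integrating the half-space exponent of a mollified normal over all scales. The same formula holds at almost every two-sided cone point of an arbitrary open set. In Lipschitz domains, the boundary coefficients for the operator and its adjoint multiply to an $A_\infty$-weight. A pure power law holds almost everywhere in all Lipschitz domains if and only if the operator is symmetric.
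\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a positive harmonic function that vanishes on a piece of the boundary of a Lipschitz domain $\Omega\subset\R^n$, and let $d_x=\dist(x,\partial\Omega)$. At a corner, $u$ may decay faster or slower than $d_x$. By Dahlberg's theorem \cite{Dah77} such points are exceptional: the quotient $u(x)/d_x$ has a positive and finite nontangential limit almost everywhere. For the Green function this limit is the density of harmonic measure, and it is an $A_\infty$-weight.

The corresponding theory for jump processes is recent. Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR26} proved a version of Dahlberg's theorem for the fractional Laplacian and for comparable \emph{symmetric} stable operators, with $d_x^s$ in the role of $d_x$. We study what happens without symmetry. Let $n\ge2$, $s\in(0,1)$, and
\begin{equation}\label{eq:A}
Au(x)=\int_{\R^n}\big(u(x)-u(x+y)+\chi(y)\,y\cdot\nabla u(x)\big)K(y)\,dy+b_0\cdot\nabla u(x),\qquad K(y)=\frac{a(y/|y|)}{|y|^{n+2s}},
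\end{equation}
where $a\in C^\infty(\mathbb S^{n-1})$ is positive. Here $\chi=0$ for $s<1/2$, $\chi=\1_{B_1}$ for $s=1/2$, and $\chi=1$ for $s>1/2$. If $s\neq1/2$, then $b_0=0$. If $s=1/2$, then $b_0\in\R^n$ is arbitrary and $\int\theta\,a(\theta)\,d\theta=0$. The operator $-A$ generates a strictly $2s$-stable process, see \cite{Sat99}. An example is the half-Laplacian with critical drift, $(-\Delta)^{1/2}+b_0\cdot\nabla$. The adjoint $A^*$ has the kernel $K(-y)$ and the drift $-b_0$. Objects associated with $A^*$ carry a star.

Let $\psi$ be the symbol of $A$, so that $Ae^{i\xi\cdot x}=\psi(\xi)e^{i\xi\cdot x}$. For $\nu\ne0$ the function $(x\cdot\nu)_+^{\gamma(\nu)}$ solves $Au=0$ in $\{x\cdot\nu>0\}$, where
\begin{equation}\label{eq:gamma}
\gamma(\nu)=s+\frac1\pi\arg\psi(\nu)\in(0,2s),\qquad \gamma^*(\nu)=\gamma(-\nu)=2s-\gamma(\nu),
\end{equation}
see \cite{DRSV22}. In smooth domains, positive solutions decay like $d_x^{\gamma(\nu(z))}$ at a boundary point $z$ with inner normal $\nu(z)$, see \cite{Jus21,DRSV22}.

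Two obstacles appear in a Lipschitz domain. The exponent depends on the normal, and the approximate normal at scale $r$ may converge arbitrarily slowly as $r\to0$. So it is not clear what the rate should be. Moreover, at a typical point the deviations of the boundary from a plane are square summable over the dyadic scales, but not summable. So the errors cannot be added up in absolute value, as they are in a barrier argument. The purpose of this work is to identify the rate and to prove that these errors cancel.

\subsection{The main result}

Fix a radial function $0\le\eta\in C_c^\infty(B_1)$ with $\eta(0)>0$. We write $\eta_r=r^{-n}\eta(\cdot/r)$ and set $\gamma(0)=\gamma^*(0)=s$.

\begin{definition}
For an open set $\Omega\subset\R^n$, $z\in\partial\Omega$ and $r,t>0$, let
\[
N_r(z)=r\,\nabla(\eta_r*\1_\Omega)(z),\qquad W(z,t)=W_\Omega(z,t)=\exp\Big(-\int_t^1\gamma\big(N_r(z)\big)\,\frac{dr}r\Big).
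\]
\end{definition}

The vector $N_r(z)$ is an inner normal mollified at scale $r$. By \eqref{eq:gamma} we have $WW^*=t^{2s}$, and $W=t^s$ if $A$ is symmetric.

We call $z\in\partial\Omega$ a \emph{two-sided cone point} if $z+\mathcal C\subset\Omega$ and $z-\mathcal C\subset\Omega^c$ for some truncated open circular cone $\mathcal C$ with vertex $0$. All boundary points of a Lipschitz domain have this property. A unit vector $\nu(z)$ is the \emph{inner normal} at $z$ if, after suitable truncation, every cone with axis $\nu(z)$ and half-angle less than $\pi/2$ may be used. A limit $x\to z$ is \emph{nontangential} if $(x-z)\cdot\nu(z)\ge c|x-z|$ for an arbitrary fixed $c>0$. Finally, let $L^1_{2s}=L^1(\R^n;(1+|x|)^{-n-2s}dx)$.

\begin{theorem}\label{th:main}
Let $\Omega\subset\R^n$ be open. Then $\mathcal H^{n-1}$-almost every two-sided cone point $z$ has an inner normal and the following property. Let $B$ be a ball centered at $z$. Assume that $u\in L^1_{2s}\cap C(B)\cap C^2(\Omega\cap B)$ vanishes in $B\setminus\Omega$ and that $Au$ is bounded in $\Omega\cap B$. Then the nontangential limit
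\[
c_u(z)=\lim_{x\to z}\frac{u(x)}{W(z,d_x)}
\]
exists and is finite. If $u\ge0$ in $\R^n$, $Au\ge0$ in $\Omega\cap B$, and $u$ does not vanish almost everywhere, then $c_u(z)>0$.
\end{theorem}

For a bounded Lipschitz domain we also obtain quantitative information. Let $\phi$ be the torsion function, that is, $A\phi=1$ in $\Omega$ and $\phi=0$ on $\Omega^c$. Let $G$ be the Green function of $\Omega$. By \cite{IW62}, harmonic measure with pole $x_0\in\Omega$ has the density $P(x_0,y)=\int_\Omega G(x_0,x)K(y-x)\,dx$ on $\R^n\setminus\ol\Omega$.

\begin{theorem}\label{th:lip}
Let $\Omega$ be a bounded Lipschitz domain.
\begin{enumerate}
\item[(i)] The functions $\log c_\phi$ and $\log c^*_{\phi^*}$ belong to $\mathrm{BMO}(\partial\Omega)$.
\item[(ii)] The nontangential limit $\mathfrak c=c_\phi c^*_{\phi^*}$ of $\phi(x)\phi^*(x)/d_x^{2s}$ is an $A_\infty$-weight. That is, there is $C=C(A,\Omega)$ such that $\fint_\Sigma\mathfrak c\le C\exp\fint_\Sigma\log\mathfrak c$ for all surface balls $\Sigma$.
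\item[(iii)] For almost every $z\in\partial\Omega$, the product $P(x_0,y)W(z,d_y)$ has a positive and finite limit as $y\to z$ nontangentially from outside.
\end{enumerate}
\end{theorem}

The function $W$ cannot be replaced by a power, even one whose exponent depends on the point.

\begin{theorem}\label{th:power}
If $A\ne A^*$, then there are a bounded $C^1$-domain $\Omega$ and a nonempty relatively open set $\Sigma\subset\partial\Omega$ such that, for almost every $z\in\Sigma$,
\[
\liminf_{t\to0+}\frac{\phi(z+t\nu(z))}{t^{\gamma(\nu(z))}}=0,\qquad \limsup_{t\to0+}\frac{\phi(z+t\nu(z))}{t^{\gamma(\nu(z))}}=\infty .
\]
Consequently, $A$ is symmetric if and only if, in every bounded Lipschitz domain, $\phi(z+t\nu(z))$ is comparable to some power of $t$ for almost every $z$.
\end{theorem}

\begin{remark}
We have $W(z,t)=t^{\gamma(\nu(z))+o(1)}$ wherever the normal exists. At a point as in Theorem \ref{th:main}, positive solutions are asymptotic to a multiple of $d_x^{\gamma(\nu(z))}$ exactly when $\int_0^1(\gamma(N_r(z))-\gamma(\nu(z)))\,dr/r$ converges. This holds almost everywhere for convex $\Omega$, because the integrand is $O(r)$ at points of second order differentiability.
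\end{remark}

\begin{remark}
The exterior cone cannot be omitted. For $s>1/2$, the function $|x_n|^{2s-1}$ is harmonic for $(-\Delta)^s$ in $\{x_n\neq0\}$. On the other hand, we do not know how far the smoothness of $a$ can be relaxed, and we do not claim that the constants are uniform as $s\to1$.
\end{remark}

\subsection{Strategy of the proof}

Consider first the Laplacian in the half-space $\{(x',t):t>0\}$, and put $\D_i=t\partial_i$. If $h=te^w$ is harmonic, then
\begin{equation}\label{eq:model}
\D_nw+|\D w|^2=-\sum_i\D_i(\D_iw).
\end{equation}
The right-hand side is a divergence with respect to $dx'dt/t$. Hence the integral of $|\D w|^2$ is controlled by the growth of the horizontal means of $w$ as $t\to0$.

Now let $h$ be a positive solution of $Ah=0$ above a Lipschitz graph, and let $w=\log(h/W)$. After flattening the boundary we derive an analogue of \eqref{eq:model}. The term $|\D w|^2$ becomes the nonnegative remainder in the chain rule for the logarithm, a nonlinear carr\'e du champ. The terms that are linear in the oscillation of the graph turn out to be divergences, up to quadratic errors.

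We have no direct bound on the means of $w$. However, $W$ cancels from $w+w^*=\log(hh^*/t^{2s})$, and the means of this sum are bounded above by a Rellich-type inequality. Adding the identities for $A$ and $A^*$ therefore bounds both nonnegative remainders. We then return to the identity for $w$ alone, and Littlewood--Paley theory shows that $w$ converges almost everywhere. General sets and solutions are treated by comparison.

\subsection{Related literature}

The exponent \eqref{eq:gamma} appears in \cite{FR18} for the half-Laplacian with drift. Juszczyszyn \cite{Jus21} found the decay of harmonic functions of nonsymmetric stable processes in $C^{1,1}$-domains. Dipierro, Ros-Oton, Serra and Valdinoci \cite{DRSV22} developed the boundary regularity theory for rough nonsymmetric kernels, with boundaries of class at least $C^{1,\alpha}$, and proved an integration by parts formula. Its boundary term is the product that we study in Theorem \ref{th:lip}(ii). For Dini-type conditions and the failure of the standard decay beyond them, see \cite{Gru24,CS25}. See also \cite{GR26} for general operators of order $2s$.

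The boundary Harnack principle \cite{Bog97,BKK15,RS19} holds in rough domains. It compares two solutions, but does not identify their common rate. The closest earlier work is \cite{CFR26}. It proves a reverse H\"older inequality for harmonic measure and $L^2$-solvability of the exterior Dirichlet problem in Lipschitz domains, for symmetric operators with angular density bounded above and below. To our knowledge, the almost everywhere rate was not known for any nonsymmetric operator \eqref{eq:A}, even in general $C^1$-domains. The form of $W$ recalls the distortion theorem of Warschawski \cite{War42}, and the statement on cone points recalls the work of McMillan \cite{McM69}.

We use several known techniques. Rellich identities were applied to harmonic measure in \cite{JK80}, and translations in the graph direction were used for the fractional Laplacian in \cite{BN23}. Weighted square estimates are obtained from the nonnegative remainder in the nonlocal chain rule in \cite{GHS24}, there for the function $u^2$. Carleson estimates for the logarithm of the Green function of second order operators appear in \cite{FLM24}. The flattening map is that of Dahlberg, Kenig and Stein. The commutator identity in Lemma \ref{lem:rules} is a form of the integration by parts in \cite{KP01}. The kernel in Lemma \ref{lem:mean} adapts a construction in \cite{Sil07}, and Lemmas \ref{lem:cut} and \ref{lem:comp} follow the method of \cite{RS19}.

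\subsection{Outline}

Section \ref{sec:prelim} collects notation and basic potential theory. Section \ref{sec:graph} contains the key estimates above a Lipschitz graph. Theorem \ref{th:main} is proved in Section \ref{sec:proof}, and Theorems \ref{th:lip} and \ref{th:power} in Section \ref{sec:lip}.

\section{Preliminaries}\label{sec:prelim}

We write $x=(x',x_n)$, and $B'_r$ denotes a ball in $\R^{n-1}$. The symbol $\asymp$ means comparability up to positive constants. A function in $L^1_{2s}$ is \emph{harmonic} in an open set if it is continuous there and solves $Au=0$ in the sense of distributions. We put
\[
T_r(u;x)=\int_{\R^n}\frac{|u(y)|}{(r+|x-y|)^{n+2s}}\,dy .
\]
This quantity changes by a bounded factor if $r$ does, or if $x$ moves by $O(r)$.

The Fourier transform of a homogeneous distribution that is smooth away from the origin has the same two properties \cite[Section 7.1]{Hor83}. Since $\operatorname{Re}\psi(\xi)>0$ for $\xi\ne0$, both $\psi$ and $\gamma$ are smooth on $\R^n\setminus\{0\}$. We also use the classical solution of the Dirichlet problem. If a bounded open set $U$ has an exterior cone at every boundary point and $g\in C(\R^n)\cap L^1_{2s}$, then there is a continuous function on $\R^n$ that is harmonic in $U$ and equals $g$ on $U^c$. It is the expectation of $g$ at the exit position of the process, cf.\ \cite{Chu86}. The boundary points are regular by scaling and the zero-one law.

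\begin{lemma}\label{lem:mean}
There is $k\in C^\infty(\R^n)$ with $\int k=1$,
\begin{equation}\label{eq:k}
k(y)\asymp(1+|y|)^{-n-2s},\qquad |\nabla^jk(y)|\le C_j(1+|y|)^{-n-2s-j},
\end{equation}
and the following property. If $u\in L^1_{2s}\cap C(B_r(x))$ satisfies $Au\le f_0$ in $B_r(x)$ in the sense of distributions, for a constant $f_0\ge0$, then
\begin{equation}\label{eq:mean}
u(x)\le\int u(x+ry)k(y)\,dy+Cr^{2s}f_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi$ be the inverse Fourier transform of $1/\ol\psi$, so that $A^*\Phi=\delta_0$. It is homogeneous of degree $2s-n$ and smooth away from $0$. It is nonnegative because it is the potential density of the process. At a zero $y\neq0$ we would have $A^*\Phi(y)<0$, so $\Phi$ is positive.

Let $L=\max_{|y|=1/2}\Phi$. Choose a smooth concave function $F$ that is the identity on $[0,L]$ and constant on $[2L,\infty)$. Then $k=A^*F(\Phi)$ is smooth. The function $\Phi_0=\Phi-F(\Phi)\ge0$ is integrable and supported in $\ol{B_{1/2}}$, and $A^*\Phi_0=\delta_0-k$. For $y\neq0$ we subtract $F'(\Phi(y))A^*\Phi(y)=0$ and find
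\[
k(y)=\int\Big[F(\Phi(y))+F'(\Phi(y))\big(\Phi(x)-\Phi(y)\big)-F(\Phi(x))\Big]K(y-x)\,dx>0 .
\]
Also $k(0)>0$, since $F(\Phi)$ is maximal at $0$. For $|y|\ge1$ we have $k=\Phi_0*K$. This proves \eqref{eq:k}. For smooth $u\in L^1_{2s}$ we have $u(0)-\int uk=\int\Phi_0\,Au$. The choice $u=1$ gives $\int k=1$. Mollification and scaling give \eqref{eq:mean}.
\end{proof}

For harmonic functions, \eqref{eq:mean} is an equality with $f_0=0$. In particular they are smooth, and the maximum principle follows by evaluating \eqref{eq:A} at an extremum. If $u\ge0$ in $\R^n$ is harmonic in $B_{2r}(x)$, then
\begin{equation}\label{eq:harnack}
u(x)\asymp r^{2s}T_r(u;x),\qquad r|\nabla u(x)|\le Cu(x).
\end{equation}

In the next two lemmas $U$ is any open set, and all balls and tails have the same center. For $\delta>0$ we fix a smooth convex function $j_\delta$ on $\R$ that vanishes on $(-\infty,\delta]$, satisfies $0\le j_\delta'\le1$, and tends to the positive part as $\delta\to0$.

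\begin{lemma}\label{lem:cut}
Let $u\in L^1_{2s}\cap C(B_{4r})\cap C^2(U\cap B_{4r})$ vanish in $B_{4r}\setminus U$, and let $Au\le f_0$ in $U\cap B_{4r}$ with $f_0\ge0$. Put $T=T_r(u)+f_0$. Then there is $\tilde u\in L^1_{2s}\cap C(B_{3r})$, as smooth as $u$ in $U\cap B_{3r}$, such that
\[
\tilde u=u\ \text{ in }B_r,\qquad \tilde u\le Cr^{2s}T\,\1_{U\cap B_{2r}}\ \text{ in }\R^n,\qquad A\tilde u\le CT\ \text{ in }U\cap B_{2r}.
\]
\end{lemma}

\begin{proof}
We may assume $r=1$. The function $j_\delta(u)$ belongs to $C^2(B_4)$. In $U\cap B_4$, convexity gives $Aj_\delta(u)\le j_\delta'(u)Au\le f_0$. Near any other point of $B_4$ it vanishes, so $Aj_\delta(u)\le0$ there. By \eqref{eq:mean} and $\delta\to0$ we obtain $u\le C_1T$ in $B_3$. Now take $\tilde u=u\1_{B_3}-C_1T\zeta$, where $0\le\zeta\le1$ is smooth, $\zeta=0$ in $B_1$, and $\zeta=1$ outside $B_2$.
\end{proof}

\begin{lemma}\label{lem:comp}
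There are $c_0,C>0$, depending only on $A$, with the following property. Let $u$ be as in Lemma \ref{lem:cut}. Let $0\le v\in L^1_{2s}\cap C(B_{4r})\cap C^2(U\cap B_{4r})$ satisfy $T_r(v)>0$ and $Av\ge-c_0T_r(v)$ in $U\cap B_{4r}$. Then
\[
u\le C\,\frac{T_r(u)+f_0}{T_r(v)}\,v\qquad\text{in }B_r .
\]
\end{lemma}

\begin{proof}
Let $r=1$, let the center be $0$, and let $L>0$. Suppose that $\Psi=Lv-\tilde u$ is negative somewhere. Then it attains its global minimum at some $x\in U\cap B_2$, and
\[
-c_0LT_1(v)-CT\le A\Psi(x)\le-c\int\frac{\Psi(y)-\Psi(x)}{(1+|y|)^{n+2s}}\,dy\le-cLT_1(v)+CT .
\]
With $c_0=c/2$ this forces $L\le CT/T_1(v)$.
\end{proof}

\begin{lemma}\label{lem:h}
Let $\varphi:\R^{n-1}\to\R$ be bounded and $M$-Lipschitz, and let $U=\{x_n>\varphi(x')\}$. There is $h\in C(\R^n)\cap L^1_{2s}$ that is positive and harmonic in $U$, zero on $U^c$, and nondecreasing in $x_n$. For some $\eps,C>0$ depending only on $A$ and $M$,
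\begin{equation}\label{eq:growth}
h(y)\le C\Big(1+\frac{|x-y|}{d_x}\Big)^{2s-\eps}h(x),\qquad x\in U,\ y\in\R^n .
\end{equation}
Moreover, $T_r(h;z)\to\infty$ as $r\to0$ for every $z\in\partial U$.
\end{lemma}

\begin{proof}
Let $L=\sup|\varphi|$ and $h_\pm=(x_n\pm L)_+^{\gamma(e_n)}$. Let $h_R$ solve the Dirichlet problem in $U\cap B_R(0)$ with data $h_-$. By the maximum principle, $h_-\le h_R\le h_{R'}\le h_+$ for $R\le R'$. The limit $h$ satisfies the mean value formula in $U$, and it is positive and harmonic there. Lemma \ref{lem:comp} gives $h_{R'}\le C(R)h_R$ in $B_{R/4}(0)$ for all $R'\ge R$. Hence $h$ is continuous at $\partial U$. For $t>0$, the function $h(\cdot+te_n)\ge h_-$ is harmonic in $U$. It therefore dominates every $h_R$, and hence $h$.

Let $x\in\ol U$ and $r\ge d_x$ with $r>0$. The ball $B_{2r}(x)$ contains a ball of radius $cr$ in $U$ whose points have distance $\asymp r$ from $\partial U$. On this ball $h\asymp r^{2s}T_r(h;x)$ by \eqref{eq:harnack}. Consequently,
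\[
T_r(h;x)-T_{2r}(h;x)\ge cr^{-n-2s}\int_{B_{2r}(x)}h\ge c\,T_r(h;x).
\]
Iteration gives $T_R(h;x)\le C(r/R)^\eps T_r(h;x)$ for $R\ge r$. This proves the last assertion. For $R=d_x+|x-y|$, Lemma \ref{lem:cut} yields $h(y)\le CR^{2s}T_R(h;x)$. Taking $r=d_x$ and using \eqref{eq:harnack}, we obtain \eqref{eq:growth}.
\end{proof}

We decrease $\eps$ so that $\gamma,\gamma^*\le2s-\eps$ and so that \eqref{eq:growth} also holds for $h^*$.

\section{Estimates above a Lipschitz graph}\label{sec:graph}

Throughout this section $\varphi$, $U$, $h$ and $h^*$ are as in Lemma \ref{lem:h}, with $M\ge1$. Constants depend only on $A$, $M$ and $\eta$.

Fix a radial function $0\le\vartheta\in C_c^\infty(B'_{1/(2M)})$ with integral one. Since it is radial, there is $\tilde\vartheta\in C_c^\infty(B'_{1/(2M)})$ with $\nabla\tilde\vartheta(y')=-y'\vartheta(y')$. For functions on $\R^{n-1}$ we write $\vartheta_t=t^{1-n}\vartheta(\cdot/t)$. On $\HH=\{X=(x',t):t>0\}$ we define
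\[
\varphi^\sharp(X)=\vartheta_t*\varphi(x'),\qquad p=\nabla_{x'}\varphi^\sharp,\qquad q=\partial_t\varphi^\sharp,\qquad \rho(X)=\big(x',t+\varphi^\sharp(X)\big).
\]
Then $|p|\le M$ and $|q|\le1/2$. The map $\rho:\HH\to U$ is a bi-Lipschitz diffeomorphism with Jacobian $1+q$, and $t/(4M)\le d_{\rho(X)}\le2t$. We put
\[
\D_i=t\partial_{x_i}\ \ (i<n),\qquad \D_n=t\partial_t,\qquad dm=\frac{dx'\,dt}t .
\]
Each $\D_i$ is skew-symmetric with respect to $m$. A function $F\ge0$ is \emph{Carleson} if $\int_{B'_r\times(0,r)}F\,dm\le Cr^{n-1}$ for all balls $B'_r$.

\subsection{A Rellich inequality for the product}

Let $V(X)=\log\big(t^{-2s}(hh^*)(\rho(X))\big)$. By \eqref{eq:harnack} we have $|\D V|\le C$.

\begin{proposition}\label{prop:rellich}
For all $x_0'\in\R^{n-1}$ and $0<t\le r$,
\[
\fint_{B'_r(x_0')}e^{V(x',t)}\,dx'\le Ce^{V(x_0',r)} .
\]
\end{proposition}

\begin{proof}
All balls in $\R^n$ are centered at $(x_0',\varphi(x_0'))$ unless stated otherwise. Choose $R=Cr\ge r$ so that $\rho(B_r'(x_0')\times(0,2r))\subset B_R$, and put $y_0=\rho(x_0',r)$. The function $v=h(\cdot+te_n)-h$ is nonnegative and harmonic in $U$. Integrating first in $x_n$ over a cylinder containing $B_{2R}$, and using \eqref{eq:growth}, we get
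\[
\int_{B_{2R}}v\le Ct\,r^{n-1}\sup_{B_{4R}}h\le Ct\,r^{n-1}h(y_0).
\]
Let $\tilde u$ be given by Lemma \ref{lem:cut} for $A^*$, $h^*$ and the radius $R$. Then $\zeta=j_\delta(\tilde u)$ belongs to $C_c^\infty(U\cap B_{2R})$. By convexity and \eqref{eq:harnack}, we have $A^*\zeta\le Cr^{-2s}h^*(y_0)\1_{B_{2R}}$ in $U$. For $x\in U^c$ we have $A^*\zeta(x)=-\int\zeta(y)K(x-y)\,dy$. We insert this into $\int vA^*\zeta=0$ and let $\delta\to0$:
\begin{equation}\label{eq:flux}
\int_{U\cap B_R}h^*(y)\int_{U^c}h(x+te_n)K(x-y)\,dx\,dy\le Ct\,r^{n-1-2s}(hh^*)(y_0).
\end{equation}
Consider $y=\rho(y',t')$ with $y'\in B_r'(x_0')$ and $t<t'<2t$. Restrict the inner integral to the ball of radius $t/(8M)$ about $(y',\varphi(y')-t/2)$, which lies in $U^c$. On this ball $h(x+te_n)\asymp h(\rho(y',t))$ by \eqref{eq:harnack}, and likewise $h^*(y)\asymp h^*(\rho(y',t))$. So the left-hand side of \eqref{eq:flux} is at least $ct\int_{B_r'(x_0')}e^{V(y',t)}\,dy'$.
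\end{proof}

\subsection{Negligible terms}

Let $\hat\gamma(p)=\gamma(-p,1)$, $\tilde p=\tilde\vartheta_t*\nabla\varphi$ and $f=\log h\circ\rho$. We define
\[
\alpha=\D f-\hat\gamma(p)e_n,\qquad \beta=|q|+|\D p|+|\D\tilde p|,\qquad \omega=|\alpha|+\beta .
\]
These functions are bounded and continuous. The function $\beta$ measures how far $U$ is from a half-space, and $\alpha$ measures how far $h$ is from the corresponding half-space solution. Each of $q$, $\D p$, $\D\tilde p$ is a convolution of $\nabla\varphi\in L^\infty$ with $\Psi_t$, for some $\Psi\in C_c^\infty$ of mean zero. By localization and Plancherel's theorem,
\begin{equation}\label{eq:beta}
\beta^2\ \text{ is Carleson.}
\end{equation}

We regard $\HH$ as a group with unit $e=(0,1)$ and product
\[
Xg=(x'+ty',t\tau),\qquad X=(x',t),\quad g=(y',\tau).
\]
Right translations preserve $m$, and left translations are hyperbolic isometries. Let $\ell(g)$ be the hyperbolic distance from $e$ to $g$. Then $\ell(g^{-1})=\ell(g)$, $\ell(g_1g_2)\le\ell(g_1)+\ell(g_2)$ and $|\log\tau|\le\ell(g)$. Let $c_g$ be the unit speed geodesic from $e$ to $g$. The vector $\xi_g=\dot c_g/(c_g)_n$ has Euclidean length one, and
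\begin{equation}\label{eq:path}
F(Xg)-F(X)=\int_0^{\ell(g)}(\D F)(Xc_g(\theta))\cdot\xi_g(\theta)\,d\theta,\qquad \log\tau=\int_0^{\ell(g)}\xi_g(\theta)\cdot e_n\,d\theta .
\end{equation}
We write $dg=dy'd\tau$, $\langle g\rangle=1+|y'|+\tau$ and $\varpi(g)=\langle g\rangle^{-n-\eps}$. Since $\ell(g)\le C(1+\log\langle g\rangle+|\log\tau|)$, every power of $\ell$ is integrable against $\varpi\,dg$.

For a bounded function $F$ we use the notation
\[
\ol F(X)=\Big(\int_\HH F(Xg)^2\,\pi(dg)\Big)^{1/2}.
\]
Here $\pi$ is a measure with $\int(1+\ell)^j\,d\pi<\infty$ for all $j$. Like the constant $C$, it depends only on $A$, $M$, $\eta$ and may be enlarged from line to line. With this convention, $C|F|\le\ol F$, and an average of $\ol F$ is again bounded by $\ol F$.

\begin{definition}
A function $F$ on $\HH$ is \emph{negligible}, written $F\equiv0$, if
\[
F=\sum_{i=1}^n\D_iH_i+R,\qquad |H|\le\ol\omega,\qquad |R|\le\ol\beta\,\ol\omega,
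\]
in the sense of distributions, with $H$ continuous. We write $F_1\equiv F_2$ if $F_1-F_2\equiv0$.

A \emph{combination} of a bounded function $F$ is a function $\Theta(X,g)=\int F(X\tilde g)\,\mu_g(d\tilde g)$. Here the signed measures $\mu_g$ depend measurably on $g$, do not depend on $X$ or $\varphi$, and satisfy $\int(1+\ell)^j\,d|\mu_g|\le C_j(1+\ell(g))^{j+2}$ for all $j\ge0$.
\end{definition}

By the Cauchy--Schwarz inequality, every combination of $F$ satisfies
\begin{equation}\label{eq:comb}
\int_\HH\Theta(X,g)^2\,\varpi(g)\,dg\le\ol F(X)^2 .
\end{equation}

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item[(a)] If $F\equiv0$ and $b$ is a fixed $C^1$-function, then $b(p)F\equiv0$.
\item[(b)] The functions $q$, $\D_ip_j$ and $\D_i(\hat\gamma(p))$, for $i\le n$ and $j<n$, are negligible. So are $\alpha_1,\dots,\alpha_{n-1}$.
\item[(c)] Let $\Theta$ be a combination of a continuous function $F$ with $|F|\le C\omega$. Let $b(p,g)$ be $C^1$ in $p$, with $|b|+|\nabla_pb|\le C(1+\ell(g))\varpi(g)$ for $|p|\le M$. Then
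\[
\int_\HH b(p(X),g)\,\Theta(X,g)\,dg\equiv F(X)\int_\HH b(p(X),g)\,\mu_g(\HH)\,dg .
\]
In particular, the left-hand side is negligible if $F$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $b(p)\D_iH_i=\D_i(b(p)H_i)-(\nabla b(p)\cdot\D_ip)H_i$, and $|\D p|\le\beta$.

(b) For $i<n$, every smooth function $F$ satisfies the commutator identity
\begin{equation}\label{eq:commutator}
\D_iF=\D_n(\D_iF)-\D_i(\D_nF).
\end{equation}
Hence $\D_ip_j\equiv0$ and $\D_i\tilde p_j\equiv0$ for $i<n$. The choice of $\tilde\vartheta$ gives $q=\sum_{j<n}\D_j\tilde p_j\equiv0$. Next, $\D_np_j=\D_jq\equiv0$, because $|q|\le\beta$. Part (a) now gives $\D_i(\hat\gamma(p))\equiv0$ for all $i$. Finally, \eqref{eq:commutator} with $F=f$ reads $\alpha_i=\D_n\alpha_i-\D_i\alpha_n-\D_i(\hat\gamma(p))\equiv0$.

(c) Fix $\tilde g$, and let $c$ and $\xi$ belong to the geodesic from $e$ to $\tilde g^{-1}$. For a test function $\zeta$, the right invariance of $m$ and \eqref{eq:path} give
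\[
\int\big(F(X\tilde g)-F(X)\big)\zeta(X)\,dm=\int F(X)\big(\zeta(X\tilde g^{-1})-\zeta(X)\big)\,dm=-\int H^{\tilde g}\cdot\D\zeta\,dm,
\]
where $H^{\tilde g}(X)=-\int_0^{\ell(\tilde g)}F(Xc(\theta)^{-1})\,\xi(\theta)\,d\theta$. Therefore, with $b=b(p(X),g)$,
\[
b\,\big(F(X\tilde g)-F(X)\big)=\sum_i\D_i\big(bH_i^{\tilde g}\big)-\sum_i(\nabla_pb\cdot\D_ip)\,H_i^{\tilde g}.
\]
We integrate against $\mu_g(d\tilde g)\,dg$. Since $\ell(c(\theta)^{-1})\le\ell(\tilde g)$, the assumptions on $b$ and $\mu_g$ imply
\[
\iint(|b|+|\nabla_pb|)\,|H^{\tilde g}|\,|\mu_g|(d\tilde g)\,dg\le\ol\omega .
\]
This proves the formula. The last assertion follows from (a).
\end{proof}

\subsection{The equation for the logarithm}

The next result is the analogue of \eqref{eq:model}.

\begin{proposition}\label{prop:log}
There is a function $\Q$ on $\HH$ such that
\[
\alpha_n+\Q\equiv0,\qquad 0\le\Q\le\ol\omega^2,\qquad |\alpha|^2\le C\Q+\ol\beta^2 .
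\]
\end{proposition}

\begin{proof}
\textit{Step 1: The mean value formula in flat coordinates.} We replace $k$ by $(8M)^nk(8M\,\cdot)$. Then the mean value formula for $h$ holds with $r=t$ in a neighborhood of $\rho(X)$. Below, $p=p(X)$ and $\hat\gamma=\hat\gamma(p(X))$. Define $\Lambda(X,g)$, $E(X,g)$ and $Y(p,g)$ by
\[
\frac{h(\rho(Xg))}{h(\rho(X))}=\tau^{\hat\gamma}e^\Lambda,\qquad \frac{\rho(Xg)-\rho(X)}t=Y+Ee_n,\qquad Y=(y',\tau-1+p\cdot y').
\]
We apply the mean value formula to $h$ at $\rho(X)$, and to $(x_n-p\cdot x')_+^{\hat\gamma}$ at $e_n$. After a change of variables,
\begin{equation}\label{eq:two}
\int_\HH\tau^{\hat\gamma}e^\Lambda J\,dg=1=\int_\HH\tau^{\hat\gamma}J_0\,dg,\qquad J=k(Y+Ee_n)\big(1+q(Xg)\big),\quad J_0=k(Y).
\end{equation}

Let $g_\theta=e+\theta(g-e)$ be the Euclidean segment. Then
\[
E=\int_0^1\Big[\big(p(Xg_\theta)-p(X)\big)\cdot y'+q(Xg_\theta)(\tau-1)\Big]d\theta .
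\]
In particular $|E|\le2M|y'|+|\tau-1|/2$, and so $1+|Y+\theta Ee_n|\asymp\langle g\rangle$ for $0\le\theta\le1$. Hyperbolic balls are convex in the Euclidean sense, so $\ell(g_\theta)\le\ell(g)$. By \eqref{eq:path}, $E/\langle g\rangle$ is therefore a sum of combinations of $q$ and the $\D_ip_j$. Also by \eqref{eq:path},
\begin{equation}\label{eq:Lambda}
\Lambda=\int_0^{\ell(g)}\alpha(Xc_g)\cdot\xi_g\,d\theta+\int_0^{\ell(g)}\big[\hat\gamma(p(Xc_g))-\hat\gamma(p(X))\big]\,\xi_g\cdot e_n\,d\theta .
\end{equation}
The first integral is a sum of combinations of the $\alpha_i$, and the measure belonging to $\alpha_n$ has total mass $\log\tau$. The second is a sum of combinations of the $\D_i(\hat\gamma(p))$. With $S=|E|/\langle g\rangle+|q(Xg)|$, inequality \eqref{eq:comb} gives
\begin{equation}\label{eq:sizes}
\int\Lambda^2\varpi\,dg\le\ol\omega^2,\qquad\int S^2\varpi\,dg\le\ol\beta^2 .
\end{equation}
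By \eqref{eq:k} and Taylor's formula, $J\asymp J_0\asymp\langle g\rangle^{-n-2s}$, $|J-J_0|\le CSJ_0$, and
\begin{equation}\label{eq:taylor}
\big|J-J_0-J_0\,q(Xg)-\partial_nk(Y)E\big|\le CS^2J_0 .
\end{equation}
Moreover, $\tau^{\hat\gamma}(1+e^\Lambda)J_0\le C\varpi$ by \eqref{eq:growth}.

\smallskip
\textit{Step 2: The identity.} Subtracting the two formulas in \eqref{eq:two} yields
\[
0=\Q_0+\int\tau^{\hat\gamma}\Lambda J_0\,dg+\int\tau^{\hat\gamma}\Lambda(J-J_0)\,dg+\int\tau^{\hat\gamma}(J-J_0)\,dg=:\Q_0+(\mathrm I)+(\mathrm{II})+(\mathrm{III}),
\]
where
\[
\Q_0=\int\tau^{\hat\gamma}\big(e^\Lambda-1-\Lambda\big)J\,dg\ge0 .
\]
Since $e^\Lambda-1-\Lambda\le\Lambda^2(1+e^\Lambda)$, we get $\Q_0\le\ol\omega^2$ from \eqref{eq:sizes}. In the same way $|(\mathrm{II})|\le\ol\beta\,\ol\omega$, so $(\mathrm{II})\equiv0$.

The coefficients $\tau^{\hat\gamma(p)}k(Y)$ and $\tau^{\hat\gamma(p)}\langle g\rangle\partial_nk(Y)$ satisfy the assumption of Lemma \ref{lem:rules}(c). Hence \eqref{eq:taylor}, \eqref{eq:sizes} and Lemma \ref{lem:rules} give $(\mathrm{III})\equiv0$. By the same lemma, only the contribution of $\alpha_n$ to \eqref{eq:Lambda} survives in $(\mathrm I)$:
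\[
(\mathrm I)\equiv\kappa(p)\,\alpha_n,\qquad \kappa(p)=\int_\HH\tau^{\hat\gamma(p)}\log\tau\;J_0\,dg .
\]
The function $\lambda\mapsto\int\tau^\lambda J_0\,dg$ is convex on $[0,2s)$ and equals $1$ at $\hat\gamma(p)>0$. Its value at $0$ is the integral of $k$ over a half-space, which is less than $1$. Its derivative $\kappa(p)$ at $\hat\gamma(p)$ is therefore positive. As $\kappa$ is $C^1$ on $\{|p|\le M\}$, Lemma \ref{lem:rules}(a) allows us to divide by it. We set $\Q=\Q_0/\kappa(p)$.

\smallskip
\textit{Step 3: The lower bound for $\Q$.} We differentiate the two mean value formulas with respect to the center, keeping the radius fixed:
\[
t\,\frac{\nabla h}h(\rho(X))=-\int\tau^{\hat\gamma}e^\Lambda\,\nabla k(Y+Ee_n)\big(1+q(Xg)\big)\,dg,\qquad \hat\gamma\cdot(-p,1)=-\int\tau^{\hat\gamma}\,\nabla k(Y)\,dg .
\]
The difference of the right-hand sides is at most $C\int\tau^{\hat\gamma}(|e^\Lambda-1|+S)J\,dg$. With $Z=e^\Lambda-1-\Lambda$ we have the elementary bound $|e^\Lambda-1|\le C(Z^{1/2}+Z)$. Since $\Q_0$ is bounded, it follows that
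\[
\Big|t\,\frac{\nabla h}h(\rho(X))-\hat\gamma\cdot(-p,1)\Big|\le C\Q_0^{1/2}+\ol\beta .
\]
By the chain rule, $\D_if=t(\partial_ih+p_i\partial_nh)/h$ for $i<n$, and $\D_nf=t(1+q)\partial_nh/h$. Hence $|\alpha|\le C\Q^{1/2}+\ol\beta$.
\end{proof}

\subsection{A Carleson estimate}

\begin{proposition}\label{prop:carleson}
The functions $\ol\omega^2$ and $\ol{\omega^*}^2$ are Carleson.
\end{proposition}

\begin{proof}
Fix $B_r'=B_r'(x_0')$ and $0<\delta<r/2$. Let $\zeta=\zeta_1(x')\zeta_2(t)$ be a smooth cutoff with $0\le\zeta_i\le1$. We choose $\zeta_1=1$ on $B_r'$, supported in $B'_{2r}$, with $|\nabla\zeta_1|\le C/r$. The function $\zeta_2$ increases from $0$ to $1$ on $[\delta,2\delta]$, equals $1$ on $[2\delta,r]$, and decreases to $0$ on $[r,2r]$. Then $\int|\D\zeta|\,dm\le Cr^{n-1}$.

By \eqref{eq:path} and right invariance, $\int|\zeta(Xg^{-1})-\zeta(X)|\,dm\le C\ell(g)r^{n-1}$. Therefore every bounded $F$ satisfies
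\begin{equation}\label{eq:unbar}
\int\zeta\,\ol F^2\,dm\le C\int\zeta F^2\,dm+C\|F\|_\infty^2\,r^{n-1}.
\end{equation}
In particular, $\int\zeta\ol\beta^2dm\le Cr^{n-1}$ by \eqref{eq:beta}.

Since $\gamma+\gamma^*=2s$, we have $\alpha_n+\alpha_n^*=\D_nV$. With $V_0=V-V(x_0',2r)$, it follows that
\begin{equation}\label{eq:onesided}
-\int\zeta\,(\alpha_n+\alpha_n^*)\,dm=\int\zeta_2'(t)\int\zeta_1(x')V_0(x',t)\,dx'\,dt\le Cr^{n-1}.
\end{equation}
Indeed, for $t\in[r,2r]$ the function $V_0$ is bounded on $B_{2r}'$. For $t\in[\delta,2\delta]$ we use $\zeta_2'\ge0$, $V_0\le e^{V_0}$ and Proposition \ref{prop:rellich}.

Let $I=\int\zeta\,(\omega^2+\omega^{*2})\,dm$, which is finite. We add the identities of Proposition \ref{prop:log} for $A$ and $A^*$ and test with $\zeta$. The vector fields $H$ are bounded. So \eqref{eq:onesided} and \eqref{eq:unbar} give
\[
\int\zeta\,(\Q+\Q^*)\,dm\le Cr^{n-1}+\int\zeta\,\ol\beta\,\big(\ol\omega+\ol{\omega^*}\big)\,dm\le Cr^{n-1}+C\big(r^{n-1}I\big)^{1/2}.
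\]
The lower bounds for $\Q$ and $\Q^*$ now yield $I\le Cr^{n-1}+C(r^{n-1}I)^{1/2}$. Thus $I\le Cr^{n-1}$. We apply \eqref{eq:unbar} once more and let $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We first treat the function $h$, in the notation of Section \ref{sec:graph}. Two lemmas are needed. The first compares $N_t$ with the slope $p$. The second turns an equation in divergence form into almost everywhere convergence.

\begin{lemma}\label{lem:normal}
Let $\tilde\gamma(X)=\gamma\big(N_t(x',\varphi(x'))\big)$, where $N_t$ is formed with the set $U$. Then
\[
\tilde\gamma\equiv\hat\gamma(p),\qquad |\tilde\gamma-\hat\gamma(p)|+t|\nabla_{x'}\tilde\gamma|\le\ol\beta .
\]
\end{lemma}

\begin{proof}
Let $z=(x',\varphi(x'))$ and $E_0=(\varphi^\sharp(X)-\varphi(x'))/t=\int_0^1q(x',\theta t)\,d\theta$. This is a combination of $q$. The change of variables from the proof of Proposition \ref{prop:log} gives
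\[
N_t(z)=-\int_\HH\nabla\eta\big(y',\tau+p\cdot y'+E+E_0\big)\big(1+q(Xg)\big)\,dg .
\]
The integrand vanishes unless $\langle g\rangle\le C$, also if $E+E_0$ is multiplied by some $\theta\in[0,1]$. If we replace $E$, $E_0$ and $q$ by zero, we obtain the value for a half-space. It is $N^0(p)=c_\eta(-p,1)/\sqrt{1+|p|^2}$, where $c_\eta=\int\eta(y',0)\,dy'$. By Taylor's formula, \eqref{eq:comb} and Lemma \ref{lem:rules},
\[
N_t(z)=N^0(p)+N^1+O\big(\ol\beta^2\big),\qquad N^1\equiv0,\qquad |N^1|\le\ol\beta .
\]
The last component of $N_t(z)$ equals $\int\eta\big(y',t^{-1}(\varphi(x'+ty')-\varphi(x'))\big)dy'\ge c$. So $N_t(z)$ and $N^0(p)$ lie in a fixed compact convex set on which $\gamma$ is smooth. Consequently,
\[
\tilde\gamma-\hat\gamma(p)=\nabla\gamma(N^0(p))\cdot N^1+O\big(\ol\beta^2\big).
\]
This is negligible and bounded by $\ol\beta$.

The matrix $t\nabla_zN_t(z)$ is given by the same integral with $\nabla^2\eta$ in place of $-\nabla\eta$. Its value for a half-space is zero, since $\nabla^2\eta$ is even and has integral zero. Hence $|t\nabla_zN_t(z)|\le\ol\beta$, which gives the gradient bound.
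\end{proof}

We shall use the following observation. If $F$ is Carleson, then by Fubini's theorem $\int_{|y'-x'|<Lt,\;t<1}F(y',t)\,t^{-n}dy'dt$ is finite for almost every $x'$ and every $L$. For such $x'$,
\begin{equation}\label{eq:whitney}
\fint_{B'_{L\delta}(x')\times(\delta,2\delta)}F\longrightarrow0\qquad\text{as }\delta\to0 .
\end{equation}
If $|\D w|$ is bounded and $F=|\D w|^2$ satisfies \eqref{eq:whitney}, then the oscillation of $w$ on these boxes tends to zero by Morrey's inequality.

\begin{lemma}\label{lem:limit}
Let $w$ be locally Lipschitz on $\R^{n-1}\times(0,1]$, and let $\D_nw=\sum_i\D_iH_i+R$ with $H$ continuous. Assume that $|\D w|^2+|H|^2+|R|$ is bounded and, extended by zero, Carleson. Then $w_0(x')=\lim_{t\to0}w(x',t)$ exists for almost every $x'$, and
\begin{equation}\label{eq:bmo}
\fint_{B_r'(x_0')}|w_0-w(x_0',r)|\,dx'\le C\qquad\text{for all }x_0'\text{ and }r\le1 .
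\end{equation}
\end{lemma}

\begin{proof}
All convolutions are in $x'$ at fixed $t$. Since $t\partial_t\vartheta_t=(\Delta\tilde\vartheta)_t$, the function $v=\vartheta_t*(w-H_n)$ satisfies
\begin{equation}\label{eq:v}
t\partial_tv=\sum_{j<n}\Big[(\partial_j\tilde\vartheta)_t*\D_jw+(\partial_j\vartheta)_t*H_j\Big]-(\Delta\tilde\vartheta)_t*H_n+\vartheta_t*R .
\end{equation}
To study $v$ on $B_r'(x_0')\times(0,r)$, we may replace $\D w$, $H$ and $R$ on the right by zero outside $B'_{2r}(x_0')\times(0,r)$. Then $\int_0^r\vartheta_t*|R|\,dt/t$ has $L^1$-norm at most $Cr^{n-1}$. Each of the other terms has the form $\Psi_t*F(\cdot,t)$, where $\Psi\in C_c^\infty$ has mean zero and $\int F^2dm\le Cr^{n-1}$.

By Plancherel's theorem, $S_\delta=\int_\delta^r\Psi_t*F(\cdot,t)\,dt/t$ converges in $L^2$ to a function $S_0$ with $\|S_0\|_2^2\le Cr^{n-1}$. The kernel $\Psi_t-\vartheta_\delta*\Psi_t$ is bounded by $C\delta t^{-n}\1_{B_t'}$ for $t>\delta$. The kernel $\vartheta_\delta*\Psi_t$ is bounded by $Ct\delta^{-n}\1_{B'_\delta}$ for $t\le\delta$. With the Hardy--Littlewood maximal operator $\mathcal M$, we thus have
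\[
|S_\delta-\vartheta_\delta*S_0|\le C\int_0^r\min\Big(\frac t\delta,\frac\delta t\Big)\,\mathcal M[F(\cdot,t)]\,\frac{dt}t .
\]
The right-hand side tends to zero wherever $\int_0^r\mathcal M[F(\cdot,t)]^2\,dt/t$ is finite, which is almost everywhere. Hence $S_\delta\to S_0$ almost everywhere.

Integrating \eqref{eq:v}, we see that $v(x',t)$ has a limit $w_0(x')$ almost everywhere, and that $\fint_{B_r'(x_0')}|w_0-v(\cdot,r)|\le C$. Since $\D w$ and $H$ are bounded, \eqref{eq:bmo} follows. Finally, \eqref{eq:whitney} for $|\D w|^2+|H|^2$ shows that $w(x',\delta)-\fint_\delta^{2\delta}v(x',t)\,dt\to0$ almost everywhere.
\end{proof}

\begin{proposition}\label{prop:graph}
Let $z=(x',\varphi(x'))$ and $w(x',t)=\log\big(h(\rho(x',t))/W_U(z,t)\big)$. Then the conclusions of Lemma \ref{lem:limit} hold for $w$. For almost every $x'$, we have the nontangential limit
\[
\lim_{y\to z}\frac{h(y)}{W_U(z,d_y)}=\nu_n(z)^{-\gamma(\nu(z))}\,e^{w_0(x')}\in(0,\infty).
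\]
\end{proposition}

\begin{proof}
For $t\le1$ and $i<n$ we have
\[
\D_nw=\alpha_n+\hat\gamma(p)-\tilde\gamma,\qquad \D_iw=\alpha_i+\int_1^{1/t}(\D_i\tilde\gamma)(x',t\tau)\,\frac{d\tau}{\tau^2}.
\]
Lemma \ref{lem:normal} and Proposition \ref{prop:log} give $|\D w|\le\ol\omega$ and $\D_nw\equiv-\Q$. Thus $\D_nw=\sum_i\D_iH_i+R$ with $|H|\le\ol\omega$ and $|R|\le\ol\omega^2$. By Proposition \ref{prop:carleson}, Lemma \ref{lem:limit} applies.

Now let $x'$ be a point at which $w_0$ exists, $\varphi$ is differentiable, and \eqref{eq:whitney} holds for $|\alpha|^2$. Write $\gamma_0=\gamma(\nu(z))$. Then $N_r(z)\to c_\eta\nu(z)$, and so
\begin{equation}\label{eq:regvar}
W_U(z,\lambda t)/W_U(z,t)\to\lambda^{\gamma_0}\qquad\text{as }t\to0,\text{ locally uniformly in }\lambda>0 .
\end{equation}
If $y=\rho(y',t)\to z$ nontangentially, then differentiability gives $|y'-x'|\le Lt$ for some $L$, and $d_y/t\to\nu_n(z)$. It also gives $p\to\nabla\varphi(x')$ in every such region. Hence $\D(f-\gamma_0\log t)=\alpha+o(1)$ there, and \eqref{eq:whitney} implies $f(y',t)-f(x',t)\to0$. Together with \eqref{eq:regvar}, this proves the formula.
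\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\textit{Step 1: Enclosing $\Omega$ between two graphs.} The set of two-sided cone points is a countable union of sets $E$ of the following kind. After a rotation, there are $M\ge1$, $\delta_0>0$ and $z_0\in E$ such that $E\subset B_{\delta_0}(z_0)$, and the cone $\{y\in B_{4\delta_0}(0):y_n>M|y'|\}$ works for all points of $E$. The class \eqref{eq:A} is invariant under rotations, so it suffices to treat one such set.

No point of $E$ lies in the interior cone of another. Hence $E$ is an $M$-Lipschitz graph over its projection $E'$. Let
\[
\varphi_1(x')=\inf_{z\in E}\big(z_n+M|x'-z'|\big),\qquad \varphi_2(x')=\sup_{z\in E}\big(z_n-M|x'-z'|\big),
\]
both truncated at the heights $(z_0)_n\pm2\delta_0$. Then $0\le\varphi_1-\varphi_2\le2M\dist(\cdot,E')$, and the epigraphs satisfy $U_1\subset\Omega\subset U_2$ within $B_{2\delta_0}(z_0)$. Let $h_1$ and $h_2$ be given by Lemma \ref{lem:h}.

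For $z\in E$ and $r<\delta_0$, the vectors $N_r(z)$ of $U_1$, $\Omega$ and $U_2$ differ by at most $Cr^{-n}\int_{B_r'(z')}\dist(y',E')\,dy'$. The integral of this bound against $dr/r$ is at most
\[
C\int_{B'_{\delta_0}(z')}\frac{\dist(y',E')}{|y'-z'|^n}\,dy' .
\]
By Marcinkiewicz's theorem \cite[Chapter I, \S2.3]{Ste70}, it is finite for almost every $z'\in\ol{E'}$. For these points, $W_\Omega(z,t)/W_{U_i}(z,t)$ has a positive and finite limit.

Fix such a point $z\in E$ at which both $\varphi_i$ are differentiable and Proposition \ref{prop:graph} holds for both $h_i$. This excludes a null set that does not depend on $u$. The two gradients agree at $z'$, because $\varphi_1-\varphi_2$ is minimal there. So $\Omega$ has an inner normal at $z$. Along nontangential approach, the distances to the three boundaries are asymptotically equal. We conclude that
\begin{equation}\label{eq:hi}
h_i(x)/W_\Omega(z,d_x)\ \text{ has a nontangential limit in }(0,\infty),\qquad i=1,2 .
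\end{equation}

\smallskip
\textit{Step 2: General solutions.} Let $u$ be as in the theorem. Lemma \ref{lem:comp}, applied to $\pm u$ and $h_2$, gives $|u|\le Lh_2$ near $z$ for some $L$. The function $u_1=u+Lh_2$ is nonnegative near $z$, and $Au_1$ is bounded in $U_1$ near $z$. Let
\[
\lambda=\liminf_{U_1\ni x\to z}\frac{u_1(x)}{h_1(x)},
\]
with unrestricted approach. By \eqref{eq:hi}, $\lambda$ is finite. We claim that $u_1/h_1\to\lambda$ nontangentially.

Let $\sigma>0$. For small $\delta$, the function $v=(u_1-(\lambda-\sigma)h_1)\1_{B_\delta(z)}$ is nonnegative, and $|Av|\le C_\sigma$ in $U_1\cap B_{\delta/2}(z)$. Suppose that $v(x_j)\ge\theta h_1(x_j)$ for some $\theta>0$ along a nontangential sequence $x_j\to z$. Let $r_j=|x_j-z|$. By \eqref{eq:harnack} and \eqref{eq:mean},
\[
\theta\,T_{r_j}(h_1;z)\le C\big(T_{r_j}(v;z)+C_\sigma\big),
\]
where $C$ depends on the aperture of the approach but not on $\sigma$. The left-hand side tends to infinity by Lemma \ref{lem:h}. For large $j$ we may therefore apply Lemma \ref{lem:comp} to $h_1$ and $v$ in $U_1$. We get $\theta h_1\le Cv$ in $B_{r_j}(z)$. Since $\liminf v/h_1=\sigma$, this means $\theta\le C\sigma$. As $\sigma$ was arbitrary, the claim follows.

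By the claim and \eqref{eq:hi}, the function $u=u_1-Lh_2$ has a finite limit $c_u(z)$. Under the sign assumptions of the theorem, Lemma \ref{lem:comp} gives $h_1\le Cu$ near $z$. Then $c_u(z)>0$ by \eqref{eq:hi}.
\end{proof}

\section{Lipschitz domains and power laws}\label{sec:lip}

In a bounded Lipschitz domain, the torsion function is nonnegative, continuous on $\R^n$ and smooth in $\Omega$. Indeed, it is obtained from a global smooth solution of $Au=\zeta$, where $\zeta\in C_c^\infty$ equals one on $\Omega$, by subtracting a solution of the Dirichlet problem. So Theorem \ref{th:main} applies to $\phi$. With $A^*$ in place of $A$, it applies to $\phi^*$ and to $G(x_0,\cdot)$.

\begin{proof}[Proof of Theorem \ref{th:lip}]
Cover $\partial\Omega$ by finitely many balls $B$ such that, in $8B$ and after a rotation, $\Omega$ agrees with the epigraph $U$ of a bounded Lipschitz function. By Lemma \ref{lem:comp}, $\phi\asymp h$ and $\phi^*\asymp h^*$ in $2B$. Also $W_\Omega\asymp W_U$ on $\partial\Omega\cap2B$ for $t\le1$. Proposition \ref{prop:graph} therefore gives
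\[
\log c_\phi=w_0+O(1),\qquad \log c^*_{\phi^*}=w_0^*+O(1)\qquad\text{on }\partial\Omega\cap2B .
\]
Let $\Sigma$ be a surface ball of small radius $r$ centered at $(x_0',\varphi(x_0'))\in B$. Its projection lies in $B_r'(x_0')$ and has comparable measure. So \eqref{eq:bmo} bounds the mean oscillations of both logarithms on $\Sigma$. Since $w+w^*=V$, Fatou's lemma, Proposition \ref{prop:rellich} and \eqref{eq:bmo} yield
\[
\fint_\Sigma\mathfrak c\le C\liminf_{t\to0}\fint_{B_r'(x_0')}e^{V(x',t)}\,dx'\le Ce^{V(x_0',r)}\le C\exp\fint_\Sigma\log\mathfrak c .
\]
In particular, $\mathfrak c$ and the two logarithms are integrable on $\partial\Omega$, which takes care of large surface balls. This proves (i) and (ii).

For (iii), let $z\in B$ be a point at which Theorem \ref{th:main} and Proposition \ref{prop:graph} hold for $A^*$. Write $\nu=\nu(z)$, $t=d_y$ and $y=z+t\zeta$. Then $\zeta$ stays bounded, and $\zeta\cdot\nu\to-1$. The set $\Omega\setminus2B$ contributes $O(1)$ to $P(x_0,y)$, and $W(z,t)\to0$. We may assume that $x_0\notin8B$. Using $WW^*=t^{2s}$, we get
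\[
P(x_0,y)W(z,t)=\int_{\{z+tx\in\Omega\cap2B\}}\frac{G(x_0,z+tx)}{W^*(z,t)}\,K(\zeta-x)\,dx+o(1).
\]
By Theorem \ref{th:main} and \eqref{eq:regvar}, the quotient tends to $c\,(x\cdot\nu)_+^{\gamma^*(\nu)}$ for $x\cdot\nu\ne0$, with some $c>0$. Lemma \ref{lem:comp} gives $G(x_0,\cdot)\le Ch^*$ in $2B$. So by \eqref{eq:growth}, the quotient is at most $C(z)(1+|x|)^{2s-\eps}$. Moreover $|\zeta-x|\ge1$ on the domain of integration. By dominated convergence, the limit is $c\int(x\cdot\nu)_+^{\gamma^*(\nu)}K(-\nu-x)\,dx$. Here we used that this integral is unchanged by translations orthogonal to $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:power}]
If $A\ne A^*$, then $\psi$ is not real, and $\gamma$ is not constant on the sphere by \eqref{eq:gamma}. After a rotation, we may assume that the derivative of $\Gamma(\sigma)=\gamma(-\sigma,0,\dots,0,1)$ does not vanish on some interval $[-\sigma_0,\sigma_0]$. Let $n_j=8^{j^2}$, $\lambda_j=2^{n_j}$ and
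\[
\varphi(x')=\sigma_0\sum_{j\ge1}4^{-j}\lambda_j^{-1}\sin(\lambda_jx_1).
\]
This function is $C^1$. Let $\Omega$ be a bounded $C^1$-domain that agrees with its epigraph near a relatively open piece $\Sigma$ of the graph.

Fix $z=(x',\varphi(x'))\in\Sigma$. Let $\sigma=\partial_1\varphi(x')$, and for $j\ge1$ let $\sigma_j$ be the corresponding derivative of the $j$-th partial sum. Let $j$ be large and $\lambda_j^{-1}<r<\lambda_{j-1}^{-1}$. In $B_r(z)$, the graph lies within $C(\lambda_{j-1}r^2+\lambda_j^{-1})$ of the plane through $z$ with slope $\sigma_{j-1}e_1$. Hence
\[
\big|\gamma(N_r(z))-\Gamma(\sigma_{j-1})\big|\le C\big(\lambda_{j-1}r+(\lambda_jr)^{-1}\big).
\]
The integral of the right-hand side against $dr/r$ over this range is bounded. With $t_j=\lambda_j^{-1}$ we obtain
\begin{equation}\label{eq:osc}
\log\frac{W(z,t_j)}{t_j^{\gamma(\nu(z))}}=\big(\Gamma(\sigma)-\Gamma(\sigma_{j-1})\big)\,n_j\log2+O(n_{j-1}).
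\end{equation}
Here $\sigma-\sigma_{j-1}=\sigma_04^{-j}(\cos(\lambda_jx_1)+\theta_j)$ with $|\theta_j|\le1/3$, and $4^{-j}n_j/n_{j-1}\to\infty$.

Up to a null set, the event $\cos(\lambda_jx_1)>1/\sqrt2$ is determined by the binary digits of $x_1/(2\pi)$ in the places $n_j+1$, $n_j+2$, $n_j+3$. These events are therefore independent, and each has probability $1/4$. The same is true of the events $\cos(\lambda_jx_1)<-1/\sqrt2$. By the Borel--Cantelli lemma, both occur infinitely often for almost every $x_1$. For such $x_1$, the expression \eqref{eq:osc} is unbounded above and below. Theorem \ref{th:main} gives the first assertion.

At these points, $\phi(z+t\nu(z))$ is not comparable to any power of $t$. Conversely, if $A=A^*$, then $W=t^s$, and Theorem \ref{th:main} gives the power law almost everywhere.
\end{proof}

\end{document}
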